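\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bZ}{\overline{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The Painlev\'e Property and the B\"acklund Transformations\\ of Polynomial Hamiltonian Systems of Any Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For semi-quasihomogeneous Hamiltonian systems of any order, B\"acklund transformations are constructed from the Painlev\'e property alone, and all of them are determined in terms of the autonomous leading part. For an integrable leading part this yields affine Weyl groups and a lattice of transformations of explicit rank.
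\end{abstract}

\section{Introduction}

This paper shows that, for a large class of equations of arbitrary order, B\"acklund transformations are a consequence of the Painlev\'e property. Usually they are obtained from an extra structure. Van der Put and Top \cite{vdPT} derive those of ${\rm PIII(D_6)}$ and ${\rm PIII(D_7)}$ from operations on linear differential modules, and Noumi and Yamada \cite{NY} build higher order systems together with explicit formulas for their symmetries. The expectation that the Laurent solutions alone should produce the transformations underlies the truncation method of Weiss \cite{We}. In order two, the affine Weyl groups found by Okamoto \cite{O2} are explained by the geometry of his spaces of initial values \cite{O1}. They act by Cremona transformations according to Sakai \cite{Sa} and by flops according to Saito and Umemura \cite{SU}. Both explanations start from an explicit list of surfaces, and no such list exists in higher dimension.

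We consider polynomial Hamiltonians $H(t,x)=H_0(x)+\cdots$ in $2g$ variables which have the Painlev\'e property. Here $H_0$ is weighted homogeneous with an isolated critical point and the dots stand for terms of lower degree (see Section~\ref{s21}). Systems of this form are studied by Chiba \cite{C1,C2}. Examples are PI, PII, PIV, their hierarchies and the Noumi--Yamada systems of type $A^{(1)}_{2g}$. No Lax pair is assumed. Suppose that there are $m$ families of Laurent solutions with the full number of free constants. The residues of $p\,dq-H\,dt$ along these families form a vector $\theta\in\C^m$, the \emph{parameters} of $H$. To $H_0$ alone we attach a group $\Gamma\subset{\rm GL}(m,\mathbb{Z})$, generated by certain reflections and by the birational symmetries of $H_0$. The results are the following.

\begin{enumerate}
\item \emph{For every $\gamma\in\Gamma$ there is a B\"acklund transformation from $H$ to a system of the same class, with the same leading part and with parameters $\gamma\theta$} (Theorem~\ref{TA}).
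\item \emph{Every B\"acklund transformation between systems with leading part $H_0$ acts on the parameters by an element of $\Gamma$, and this element determines it up to a polynomial change of variables} (Theorem~\ref{TB}).
\item \emph{Let $H_0$ be integrable, with commuting integrals $h=(h_1,\dots,h_g)$. If $\delta$ is an irreducible polynomial and $\delta(h(x))$ has at least two distinct irreducible factors, then these are the nodes of an affine Dynkin diagram whose Weyl group lies in $\Gamma$. Moreover, $\Gamma$ contains a lattice of rank $m-r$, where $r$ is the rank of the group spanned by the pole divisors in the N\'eron--Severi group of a general Liouville torus} (Theorems~\ref{TC} and~\ref{TD}).
\end{enumerate}

Here is an \emph{outline} of the method. Rescaling the variables joins $H$ to $H_0$ in a family over a line. We take the set $\cZ$ of all meromorphic solutions of this family. Its general fiber is the Okamoto space of $H$ and its special fiber $Z$ is that of $H_0$. By counting poles we compactify $\cZ$ to a projective family $\cX$ with nef anticanonical divisor, to which the minimal model program applies. A birational symmetry of $Z$ lifts to a sequence of flops of $\cX$. A contractible divisor of $Z$ which does not deform gives a flop of $\cX$ that leaves $Z$ unchanged. In both cases the new family contains a new affine space, on which the equation is again polynomial.

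Several ideas are borrowed. The interpretation by flops is that of \cite{SU}. The space of all solutions goes back to Palais \cite{Pa}, and its decomposition by Laurent series occurs in \cite{AvMV,C1,C2}. Flops in families are treated in \cite{KM1}. Reflections in exceptional divisors of symplectic varieties are studied in \cite{Dr,Ma,Na}, and the curves in singular Lagrangian fibers in \cite{HO}.

\section{The Okamoto space and its degeneration}

\subsection{Definition of the family}\label{s21}

The variables $x=(q_1,\dots,q_g,p_1,\dots,p_g)$ have positive integer weights $w_1,\dots,w_{2g}$ such that $w_i+w_{g+i}=w$ is independent of $i$. All degrees are weighted degrees. Put $\sigma=\sum dp_i\wedge dq_i$ and $\|x\|=\max|x_i|^{1/w_i}$. Let $H_0$ be a homogeneous polynomial of degree $w+1$ whose only critical point is $0$.

The set ${\bf S}(H_0)$ consists of the polynomials
\[
H(t,x)=H_0(x)+(\text{terms of degree}\le w\text{ in }x),
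\]
with coefficients holomorphic on some disc $T$, such that every solution of $q_i'=\partial H/\partial p_i$, $p_i'=-\partial H/\partial q_i$ is meromorphic on $T$. The disc may be replaced by a smaller one at any time. We suppose that ${\bf S}(H_0)$ is not empty.

A \emph{B\"acklund transformation} is a birational map $x\mapsto x'$, with coefficients meromorphic in $t$, which preserves $\sigma$ for fixed $t$ and carries one such system into another.

\subsection{The construction of the space $\cZ$}

Fix $H\in{\bf S}(H_0)$, a point $t\in T$, and $a>0$ such that the closed disc of radius $2a$ around $t$ lies in $T$. Consider the system, with independent variable $\tau$, of the Hamiltonian
\begin{equation}\label{e1}
\hbar^{w+1}H\big(t+\hbar\tau,\ \hbar^{-w_1}x_1,\dots,\hbar^{-w_{2g}}x_{2g}\big).
\end{equation}
This expression is holomorphic at $\hbar=0$, where it equals $H_0$. For $\hbar\ne0$ the solutions are the $\hbar^{w_i}x_i(t+\hbar\tau)$, with $x$ a solution for $H$.

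We use Rothstein's theorem in the following form \cite{Sh}. \emph{Let $B$ be a ball and $\Delta_0\subset\Delta$ two discs. If $f$ is holomorphic on $B\times\Delta_0$ and $f(b,\cdot)$ extends meromorphically to $\Delta$ for almost all $b$, then $f$ extends meromorphically to $B\times\Delta$.} Hence the solutions of \eqref{e1} are meromorphic jointly in $\tau$, $\hbar$, $t$ and the initial values, and this includes $\hbar=0$.

Let $\cZ$ be the set of pairs $z=(\hbar,x(\tau))$, where $x$ is a meromorphic solution of \eqref{e1} on $\{\tau\mid t+\hbar\tau\in T\}$. For each $\tau_0$, the map $z\mapsto(\hbar,x(\tau_0))$ is a chart on the set of solutions which are holomorphic at $\tau_0$. The transition maps are given by analytic continuation. They are holomorphic and preserve $\sigma$. Any two points lie in a common chart. Thus $\cZ$ is a Hausdorff complex manifold and $\hbar:\cZ\to\C$ is a submersion with symplectic fibers. The fiber $U=\hbar^{-1}(1)$ is the \emph{Okamoto space} of $H$ at $t$. The fiber $Z=\hbar^{-1}(0)$ depends only on $H_0$.

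The $x_i:=x_i(0)$ are meromorphic functions on $\cZ$. The solutions with a pole at $\tau=0$ form a hypersurface $\Theta$, and $\cZ\setminus\Theta=\C\times\C^{2g}$. The group $\C^*$ acts by
\[
\lambda\cdot(\hbar,x_i(\tau))=(\lambda\hbar,\lambda^{w_i}x_i(\lambda\tau)),
\]
and $\sigma$ has weight $w$. Letting $t$ vary, one obtains a manifold $\cZ_T$ with a holomorphic vector field $\partial=d/d\tau$. It raises weights by one and satisfies $\partial t=\hbar$. The \emph{multiplicity} of a pole of $z$ is the intersection multiplicity of its trajectory with the hypersurface $\Theta$ of $\cZ_T$. Let $n(z,R)$ be the number of poles in $|\tau|<R$, counted with multiplicity. Then $n(\lambda z,R)=n(z,|\lambda|R)$.

\begin{Lemma}\label{L1}
Let $d(\tau)$ be the distance from $\tau$ to the poles of $z$. There is a constant $C$, independent of $z$, such that $\|x(\tau)\|\le C(|\hbar|+1/d(\tau))$ for $|\hbar\tau|\le a$.
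\end{Lemma}

\begin{proof}
We use Zalcman's rescaling \cite{Za}. If the statement fails, there are solutions $(\hbar_k,x^{(k)})$, holomorphic on discs $|\tau-\tau_k|\le d_k$, with $|\hbar_k\tau_k|\le a$, $|\hbar_k|d_k\le a$ and $d_k\|x^{(k)}(\tau_k)\|\to\infty$. Let $(d_k-|\tau-\tau_k|)\|x^{(k)}(\tau)\|$ be maximal at $\tau_k'$ and put $M_k=\|x^{(k)}(\tau_k')\|$. Then $\hbar_k/M_k\to0$. The vectors with coordinates $M_k^{-w_i}x^{(k)}_i(\tau_k'+u/M_k)$ have norm $1$ at $u=0$ and norm $\le2$ on discs whose radii tend to $\infty$. A subsequence converges to a bounded entire solution for $H_0$. This is a nonzero constant, and so a nonzero critical point of $H_0$.
\end{proof}

If $n(z,R)$ is bounded, then some point of $|\tau|\le R/2$ keeps a fixed distance from the poles. Therefore \emph{a subset of $\cZ$ on which $|\hbar|\le a/R$ and $n(z,R)$ is bounded is relatively compact}.

The fixed points of $\C^*$ are the \emph{balances}, that is, the solutions $x_i=c_i\tau^{-w_i}$ for $H_0$, including $0$. The vectors $c$ form an affine algebraic set, which is bounded by Lemma~\ref{L1}. So there are finitely many balances. Let $m_0$ be the largest multiplicity of their poles. Let $Z_0\subset Z$ be the set of solutions with finitely many poles. By Lemma~\ref{L1} these are the rational solutions.

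\begin{Lemma}\label{L2}
The limit of $\lambda z$ for $\lambda\to0$ exists for every $z\in\cZ$. There is a proper continuous function $\rho:\cZ\to[0,\infty)$ with $\rho(\lambda z)=|\lambda|\rho(z)$ and $\rho^{-1}(0)=Z_0$. The set $Z_0$ lies in a finite union of immersed submanifolds of dimension $\le g$.
\end{Lemma}

\begin{proof}
Let $z$ have multiplicity $k\ge0$ at $\tau=0$. For $\lambda\to0$ the points $\lambda z$ stay in a compact set. By Hurwitz's theorem each limit point has $\hbar=0$ and exactly $k$ poles, all at $0$. For such a point the $\tau^{w_i}x_i$ are bounded, so it is a balance. The set of limit points is connected, hence a single balance. In particular $k\le m_0$.

If $z\in Z_0$ has $k$ poles in all, the same argument applies for $\lambda\to\infty$ and gives $k\le m_0$. So $Z_0$ lies in the union of the manifolds attracted by the balances for $\lambda\to\infty$. These have dimension $\le g$, because $\sigma$ pairs the tangent weights $j$ and $w-j$.

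Finally, put $1/\rho(z)=\sup\{R\le a/|\hbar| \mid n(z,R)\le m_0\}$. Then $\rho$ is finite, homogeneous and vanishes exactly on $Z_0$. It is continuous by Hurwitz's theorem and proper by the compactness statement above.
\end{proof}

\subsection{The compactification $\cX$}

Define
\[
\cX=\{(z,y,\epsilon)\in\cZ\times\C^2\mid \hbar(z)=\epsilon y,\ \rho(z)+|y|>0\}/\C^*,
\]
where $\lambda(z,y,\epsilon)=(\lambda z,\lambda y,\epsilon)$. By Lemma~\ref{L2} this is the quotient of a manifold by a proper action with finite stabilizers, and $\epsilon:\cX\to\C$ is proper. The action is free outside codimension two, since no $\lambda\neq1$ preserves the vector field $\partial$ on $Z$.

The divisor $N=\{y=0\}$ equals $D\times\C$, where $D=(Z\setminus Z_0)/\C^*$ is irreducible. Taking $y=1$ identifies $\cX\setminus N$ with $\cZ$ and $\epsilon$ with $\hbar$. The action on $\cZ$ extends to $\cX$ by $(z,y,\epsilon)\mapsto(z,y/\lambda,\lambda\epsilon)$. We write $\bZ=Z\cup D$ and $X=U\cup D$ for the fibers over $0$ and $1$. Over $\C^*$ one has $\cX=X\times\C^*$. The form $d\hbar\wedge\sigma^g$ shows that
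\begin{equation}\label{e2}
K_{\cX}\sim-(gw+1)N.
\end{equation}
The space $\cX$ has quotient singularities, and the pairs $(\cX,\bZ)$, $(\bZ,D)$ and $(X,D)$ are purely log terminal (plt). See \cite{KM2} for this terminology.

\begin{Proposition}\label{P1}
The space $\cX$ is an algebraic variety, projective over $\C$, with an algebraic action of $\C^*$. The divisor $N$ is nef over $\C$.
\end{Proposition}

\begin{proof}
1.~\emph{$N$ is nef on $\bZ$.} Suppose that $N\cdot C<0$ for an irreducible curve $C$. Then $C\subset D$. On a suitable smooth finite cover of $C$ there is a line bundle $M$ of positive degree, together with an equivariant map from the complement $M^\times$ of its zero section to $Z\setminus Z_0$. Let $P\subset M^\times$ be the analytic curve formed by the solutions with a pole at $\tau=1$. Now $\lambda z$ has a pole at $1$ exactly when $z$ has a pole at $\lambda$. So $P$ meets every fiber in an infinite discrete sequence tending to $\infty$.

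The section at infinity of $M$ has negative normal bundle and can be contracted to a point. By the Remmert--Stein theorem the closure of $P$ is analytic at this point. It meets the closure of a fiber in a sequence converging to the point, and therefore contains that fiber. This is a contradiction.

2.~\emph{$A=\Theta+(m_0+1)N$ is ample on $\bZ$.} Let $Y\subset\bZ$ be irreducible, let $\hat Y\subset Z\times\C$ be its preimage, and let $j\le m_0$ be the multiplicity at $\tau=0$ of a general point of $\hat Y$. If $f$ is a local equation of $\Theta$, then $f,\dots,\partial^{j-1}f$ vanish on $\hat Y$. So the functions $\partial^jf$ glue to a nonzero section of weight $j$ of $O(\Theta)|_{\hat Y}$. Thus the class $L=(\Theta+jN)|_Y$ is $\Q$-effective. Applied to curves, this shows that $\Theta+m_0N$ is nef.

The Laurent coefficients of the $x_i(\tau)$ at $0$ become holomorphic on $\hat Y$ after multiplication by powers of this section. They have weights $\ge0$ by Lemma~\ref{L1}. Together with $y$ they separate the general points of $\hat Y$. Taking monomials of a common weight $b$ in them, one sees that $kL+bN|_Y$ is big for all large $k$. Hence $A|_Y$ is nef and big. In particular $\bZ$ is a Moishezon space, and the Nakai--Moishezon criterion \cite[Theorem~3.11]{Ko} shows that $A$ is ample.

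3.~Ampleness is open in proper families. Using the action, we conclude that $A$ is ample over all of $\C$. Homogeneous sections of a multiple of $A$ embed $\cX$ equivariantly in some $\mathbb{P}^k\times\C$. The image is the closure of the orbit of the projective variety $X$, so it is algebraic. Every curve in a fiber degenerates under $\C^*$ to an effective cycle in $\bZ$. Hence $N$ is nef over $\C$.
\end{proof}

The $x_i$ are homogeneous meromorphic functions on $\cX$, hence rational functions. So $\C\times\C^{2g}$ is a Zariski open subset of $\cZ$.

\subsection{The parameters}\label{s24}

By Lemma~\ref{L2} and \cite{BB}, $\cZ$ is a disjoint union of affine spaces, one for each balance. The cell of a balance consists of the points which tend to it for $\lambda\to0$. Since $d\hbar\ne0$ and $\hbar$ has weight one, $\hbar$ is part of a homogeneous coordinate system on each cell. The open cell is $\cZ\setminus\Theta$.

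The balances $b_1,\dots,b_m$ whose cells have codimension one are called \emph{principal}. The closures $\Theta_1,\dots,\Theta_m$ of these cells are the components of $\Theta$, and each of them cuts out a prime divisor on $Z$ and on $U$. Therefore restriction identifies
\[
\Lambda:=\mathbb{Z}\Theta_1\oplus\dots\oplus\mathbb{Z}\Theta_m=\Pic\cZ=\Pic Z=\Pic U,
\]
and $\Cl\cX=\Cl\bZ=\Lambda\oplus\mathbb{Z}N$. Moreover $H^2(U,\C)=\Lambda_\C$.

Let $\theta_j$ be the residue of $\alpha=\sum p_idq_i-H\,dt$ along a general solution with a pole of type $b_j$, and put $\theta=\sum\theta_j\Theta_j$. On the union over $t$ of the spaces $U$, the form $d\alpha$ is holomorphic, since it is the form $\sigma$ in the initial values. It vanishes on the solution curves. Evaluating the relative class $(d\alpha,\alpha)$ on a small disc in a solution curve transversal to $\Theta_j$, one finds
\begin{equation}\label{e3}
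[\sigma]=-2\pi i\,\theta\quad\text{in }H^2(U,\C).
\end{equation}
In particular $\theta$ depends neither on the chosen solutions nor on $t$. We call it the vector of \emph{parameters} of $H$.

\section{Flops}

\subsection{The minimal model program}\label{s31}

Let $V$ be a $\Q$-factorial klt variety, projective over a point or over the line. Suppose that $K_V\sim-(gw+1)N$ with $N$ nef. We need two consequences of \cite{BCHM,Ka1}. Compare \cite{Ka2}.

1.~\emph{Let $L$ be a big class. For $k\gg0$ there is a finite sequence of divisorial contractions and flops of extremal rays $R$, with $L\cdot R<0$ and $N\cdot R=0$, after which $L+kN$ is nef.}

Indeed, $L$ is ample plus effective. So for small $\eta>0$ and any rational $b\ge0$, the class $\eta L+(gw+1+b)N$ contains a big klt boundary $\Delta_b$. One has $K_V+\Delta_b\sim_\Q\eta L+bN$, and the program with scaling for this pair terminates \cite{BCHM}. A ray which is negative for $K_V+\Delta_0$ is spanned by a curve with $-\eta L\cdot C\le2\dim V$ \cite{Ka1}. If $eN$ is Cartier and $b>2e\dim V$, it follows that the contracted ray has $N\cdot R=0$. Then $eN$ descends to a nef Cartier divisor, and the argument repeats at the next step.

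2.~\emph{A birational map between two such varieties which is an isomorphism in codimension one and preserves $N$ is a composition of flops of rays with $N\cdot R=0$.}

Apply 1.\ to the transform $L$ of an ample class. No divisor is contracted, since $L+kN$ is movable. The result maps to the target by a small morphism, and this is an isomorphism because the target is $\Q$-factorial.

From now on all rays satisfy $N\cdot R=0$. A \emph{model} of $\bZ$, or of $\cX$ over $\C$, is a variety obtained from it by finitely many flops. The connected group $\C^*$ acts on every model. The \emph{open part} of a model is the complement of $N$. For two models the pullbacks of $N$ to a common resolution agree, and so do the preimages of the open parts. We also recall that the exceptional locus of a ray is covered by rational curves in that ray \cite{Ka1}.

\subsection{Roots and the group $\Gamma$}

A \emph{root} is a prime divisor $E\subset Z$ which is contracted by an extremal ray $R$ on some model of $\bZ$.

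\begin{Lemma}\label{L3}
Let $E$ be a root. The closure $C_E$ of a general leaf of $\ker(\sigma|_E)$ is a compact rational curve in $Z$, with the following properties.
\begin{enumerate}
\item[\rm(a)] An irreducible subvariety of $E$ of dimension $2g-2$ meets $C_E$ if and only if $\sigma^{g-1}$ is nonzero on it.
\item[\rm(b)] Any given sequence of flops of $\bZ$ is an isomorphism near a general $C_E$, and $C_E$ spans $R$.
\item[\rm(c)] $E\cdot C_E\in\{-1,-2\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A resolution $\tilde E$ of $E$ is covered by compact rational curves, coming from $R$. A general one is free, so its tangent lies in the kernel of every holomorphic $2$-form. The kernel of $\sigma|_E$ has rank one. So these curves are the closures of the leaves, and only one of them passes through a general point. They are the general fibers of a ruling $\tilde E\dashrightarrow S$, and $\sigma$ comes from a generically nondegenerate form on $S$. A divisor of $\tilde E$ which dominates $S$ has $\sigma^{g-1}\ne0$. Any other divisor is tangent to the leaves and has $\sigma^{g-1}=0$. This gives (a). It also shows that $C_E$ avoids any given subvariety of dimension $<2g-2$.

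Suppose that $C_E$ avoids the loci of the first few flops and meets a component $Y$ of the next one. Then $Y$ is birational to a subvariety of $Z$ of dimension $2g-2$ on which $\sigma^{g-1}\neq0$. This is impossible, since $Y$ is covered by compact rational curves. This gives (b).

The exceptional divisors of $\tilde E\to E$ miss $C_E$, and $K_Z=0$. By adjunction $-2=K_{\tilde E}\cdot C_E\le E\cdot C_E$, the difference coming from the conductor. Finally $E\cdot R<0$.
\end{proof}

By (c), the reflection
\[
s_E(L)=L-2\,\frac{L\cdot C_E}{E\cdot C_E}\,E
\]
lies in ${\rm GL}(\Lambda)$. Let $\Bir(H_0)$ be the group of birational maps $f$ of $Z$ which are isomorphisms in codimension one, commute with $\C^*$, and preserve $\sigma$ and $H_0$. The valuation $\ord_D$ is determined by the grading. So $f$ is also an isomorphism of $\bZ$ in codimension one, and it preserves $D$.

\emph{We define $\Gamma\subset{\rm GL}(\Lambda)$ as the group generated by the $s_E$, for all roots $E$, and the $f_*$, for all $f\in\Bir(H_0)$.} It depends only on $H_0$.

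\subsection{Lifting to the family}\label{s33}

Call a model $\cX_1$ of $\cX$ \emph{good} if its special fiber $\bZ_1$ is a model of $\bZ$, by the natural birational map, and the restriction $\Cl(\cX_1)_\Q\to\Cl(\bZ_1)_\Q$ is bijective. The \emph{marking} of $\cX_1$ is the restriction map for the open parts,
\[
\gamma_1:\ \Lambda_\Q=\Cl(\cZ_1)_\Q\longrightarrow\Cl(Z_1)_\Q=\Lambda_\Q .
\]
The family $\cX$ is good and its marking is the identity.

For a good model, the cone of curves over $\C$ equals that of $\bZ_1$, since curves degenerate into $\bZ_1$. A class which is nef and big on $\bZ_1$ is nef and big over $\C$, and conversely. Such a class is semiample by \eqref{e2} and the base point free theorem. So every birational extremal contraction $c:\bZ_1\to Y$ extends to a birational extremal contraction $\tilde c:\cX_1\to\cY$ over $\C$, and every $\tilde c$ arises in this way. The special fiber of $\cY$ is $Y$, because $R^1\tilde c_*O=0$.

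\begin{Proposition}\label{P2}
Let $\cX_1$ be good and let $c$, $\tilde c$ be as above.
\begin{enumerate}
\item If $c$ is small, then $\tilde c$ is small. Its flop $\cX_2$ is good, the special fiber of $\cX_2$ is the flop of $c$, and $\gamma_2=\gamma_1$.
\item If $\bZ_1\cong\bZ$, compatibly with $\C^*$ and $D$, then $\cZ_1$ is smooth and has a cell decomposition as in Section~\ref{s24}.
\item If $c$ contracts a root $E$ and $\tilde c$ is small, then its flop $\cX_2$ is good, $\bZ_2=\bZ_1$ and $\gamma_2=s_E\gamma_1$.
\item If $c$ contracts a root $E$ and $(\gamma_1\theta)\cdot C_E\neq0$, then $\tilde c$ is small.
\end{enumerate}
In particular every model of $\cX$ is good, and its marking is a product of reflections $s_E$.
\end{Proposition}

\begin{proof}
Suppose that $\tilde c$ is small, with flop $\cX_2$. We first show that \emph{every prime divisor $P$ of $\bZ_2$ is a divisor of $\bZ$}. The flops are crepant for $K$, for $N$ and for the special fiber. So $(\cX_2,\bZ_2)$ is plt and $\bZ_2$ is a normal Cartier divisor. By adjunction, $(\bZ_2,N|_{\bZ_2})$ has the same discrepancies as $(\bZ,D)$. The variety $\cX_2$ is smooth at the generic point of $P$. If $P\subset N$, its coefficient in $N|_{\bZ_2}$ is therefore at least one, and $P=D$ because $(\bZ,D)$ is plt. If $P\not\subset N$, then $P$ has discrepancy zero and its center meets the smooth variety $Z$. So it is a divisor of $Z$.

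1.~An exceptional divisor of $\tilde c$ would cut out an exceptional divisor of $c$. So $\tilde c$ is small. By the above, $\bZ_2\to Y$ is small. The flop is an isomorphism at the generic points of all divisors of $\bZ_1$ and $\bZ_2$, so restriction commutes with strict transform. A class which is negative on the ray becomes ample on $\bZ_2$ over $Y$. Hence $\bZ_2$ is the flop of $c$.

2.~Every point of $\cZ_1$ has a limit in $Z_1$ for $\lambda\to0$. Indeed, this holds for $\cZ$, and the two open parts have a common equivariant resolution which is proper over both. The singular locus of $\cZ_1$ is closed and invariant, and it misses the smooth Cartier divisor $Z_1$. So it is empty, and Section~\ref{s24} applies.

We note a consequence. By 1., any good model can be flopped, without changing its marking, to one with special fiber $\bZ$. There restriction is an isomorphism of the integral Picard groups, by 2. \emph{So the marking of a good model lies in ${\rm GL}(\Lambda)$.}

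3.~The flopped curves degenerate into $\bZ_2$, so $\bZ_2\to Y$ is not an isomorphism. Since $Y$ is $\Q$-factorial, this map has an exceptional divisor, which can only be $E$. Then $-E$ is ample over $Y$ on both $\bZ_1$ and $\bZ_2$, and so $\bZ_2=\bZ_1$.

Let $\mathcal{E}$ be the class on $\cX_1$ which restricts to $E$. Its transform on $\cX_2$ is ample over $\cY$. The restriction of this transform to $\bZ_2$ is trivial outside $E$. So it equals $-kE$ with a rational $k>0$. The classes pulled back from $\cY$ restrict as before. Thus $\cX_2$ is good, and $\gamma_2\gamma_1^{-1}$ fixes the hyperplane orthogonal to $C_E$ and sends $E$ to $-kE$. This map lies in ${\rm GL}(\Lambda)$, so $k=1$ and it is $s_E$.

4.~Suppose that $\tilde c$ is divisorial. Its exceptional divisor is neither $N$ nor $\bZ_1$. So the open part $U_1$ of the fiber over $1$ contains a compact curve in the ray. On a common resolution of $U$ and $U_1$, the form $\sigma$ is holomorphic and its class vanishes on every compact curve. By \eqref{e3}, this class differs from the pullback of $-2\pi i\theta$ from $U_1$ by a combination of exceptional divisors. The combination is numerically trivial over $U_1$, hence zero by the negativity lemma. So $\theta$ vanishes on the ray, which means that $(\gamma_1\theta)\cdot C_E=0$.
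\end{proof}

\section{B\"acklund transformations}

\subsection{The construction of the transformations}

\begin{Theorem}\label{TA}
Let $H\in{\bf S}(H_0)$ have parameters $\theta$ and let $\gamma\in\Gamma$. There is a B\"acklund transformation from $H$ to some $H'\in{\bf S}(H_0)$ with parameters $\gamma\theta$.
\end{Theorem}

\begin{proof}
It suffices to treat the generators of $\Gamma$.

1.~\emph{The new model.} For $\gamma=f_*$, write $f$ as a composition of flops (Section~\ref{s31}) and lift these by Proposition~\ref{P2}.1. For $\gamma=s_E$ and $\theta\cdot C_E=0$, one has $\gamma\theta=\theta$ and the identity will do. For $\gamma=s_E$ and $\theta\cdot C_E\ne0$, put $f={\rm id}$. Lift the flops leading to a model on which $E$ is contracted, apply parts 4 and 3 of Proposition~\ref{P2}, and lift the flops leading back to $\bZ$.

For every $t$ this gives a model $\cX'$ whose special fiber is identified with $\bZ$ by means of $f$. Under this identification, restriction to $Z$ is the map $\gamma$. The open part $\cZ'$ is smooth. Its open cell has homogeneous coordinates $\hbar,x_1',\dots,x'_{2g}$, where $x_i'$ can be any regular function of weight $w_i$ on the cell which restricts to $x_i\circ f$. The complement $\Theta'$ of the cell has components $\Theta_j'$, belonging to the balances $b_j$. The class of $\Theta'_j$ is $\gamma^{-1}\Theta_j$. Therefore
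\begin{equation}\label{e4}
\theta=\sum(\gamma\theta)_j\,\Theta_j'.
\end{equation}

2.~\emph{Dependence on $t$.} The class $L=\sum L_j\Theta_j$ of $\Theta'$ does not depend on $t$. The space $H^0(\cZ,kL)$ consists of the polynomials in $\hbar,x$ with a pole of order $\le kL_j$ along $\Theta_j$. In each degree this is a system of linear equations whose coefficients are holomorphic in $t$. Let $P\in H^0(\cZ,L)$ be the section with divisor $\Theta'$. It spans the part of lowest degree, it is not divisible by $\hbar$, and
\[
\C[\hbar,x']=\bigcup_kP^{-k}H^0(\cZ,kL).
\]
Near a very general $t$, the finitely many spaces needed here have constant dimension. So, after shrinking $T$, we can take $P$ and the $x_i'$ to depend holomorphically on $t$.

In the coordinates $x'$, the relative form $\sigma$ is polynomial, closed, of weight $w$, and standard modulo $\hbar$. Suppose that it is standard modulo $\hbar^k$. The error is $d\beta$, with $\beta$ homogeneous and divisible by $\hbar^k$. Adding to $x'$ the vector field which corresponds to $\beta$ under the standard form, with the appropriate sign, makes $\sigma$ standard modulo $\hbar^{k+1}$. For reasons of weight this stops after finitely many steps. So we may suppose that $\sigma=\sum dp_i'\wedge dq_i'$.

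3.~\emph{The new system.} The vector field $\partial$ is holomorphic on $\cZ_T$, and $x_i'$ has poles only along $\Theta'$. The same is then true of $\partial x_i'$. Since $\cZ$ and $\cZ'$ are isomorphic in codimension one, $\partial x_i'$ is a polynomial in $\hbar,x'$, homogeneous of degree $w_i+1$. At $\hbar=0$ these polynomials form the vector field of $H_0(x')$, because $f$ preserves $\sigma$ and $H_0$.

Now put $\hbar=1$. The system for $x'$ is polynomial and its flow preserves $\sigma$. So it has a polynomial Hamiltonian $H'$, and the leading part of $H'$ is $H_0$. Almost all of its solutions are images of solutions for $H$ and are meromorphic. By Rothstein's theorem all of them are. Thus $H'\in{\bf S}(H_0)$.

A general point of $\Theta_j'$ tends to $b_j$ under rescaling. So the solution through it has, in the coordinates $x'$, a pole of type $b_j$. Now \eqref{e3}, applied to $H'$, and \eqref{e4} show that the parameters of $H'$ are $\gamma\theta$.
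\end{proof}

\subsection{The determination of all transformations}

\begin{Theorem}\label{TB}
Let $\phi$ be a B\"acklund transformation from $H\in{\bf S}(H_0)$ to $H'\in{\bf S}(H_0')$, where the weights for $H_0'$ may differ from those for $H_0$.
\begin{enumerate}
\item One has $w=w'$. For general $t$, $\phi$ extends to a composition of flops $\cX\dashrightarrow\cX'$. Its restriction $f:Z\dashrightarrow Z'$ is an isomorphism in codimension one, commutes with $\C^*$, preserves $\sigma$ and satisfies $H_0'\circ f=H_0$.
\item Suppose that $H_0'=H_0$, with the same weights. Then the induced map $\phi_*:\Lambda\to\Lambda$ lies in $\Gamma$ and $\theta'=\phi_*\theta$. If $\phi_*$ is the identity, then $\phi$ is a polynomial automorphism with $\deg x_i'\le w_i$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The main point is that the differential equation determines the divisor $D$. We let $t$ vary and consider the prime divisors $\nu$, dominating $T$, on a common resolution of the families of the spaces $X$ and $X'$. Define
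\[
a(\nu)=-1-\ord_\nu(\sigma^g\wedge dt),\qquad
b(\nu)=\max_u\big(\ord_\nu u-\ord_\nu(du/dt)\big).
\]
Here $u$ runs over the nonzero meromorphic functions near a general point of $\nu$, and $d/dt$ is the derivative along solutions. Both numbers are the same for $H$ and for $H'$.

Near $D$, take a local smooth cover of $X$, given by a slice for the action on $\cZ\setminus Z_0$, and let $y=0$ define $D$ on it. There $d/dt=y^{-1}\xi$, where the holomorphic vector field $\xi$ is induced by $\partial$ and is tangent to $y=0$. The field $\xi$ has no zeros on $y=0$. Indeed, a point of $Z$ where $\partial$ is tangent to the orbit of $\C^*$ is a translate of a balance, and so lies in $Z_0$. Hence there is a local unit $u$ such that $\xi u$ is a unit. Combining this with \eqref{e2} and the fact that $(X,D)$ is plt, we obtain the following.
\begin{itemize}
\item If the center of $\nu$ lies in $D$, then $b(\nu)\ge\ord_\nu(D)>0$ and $a(\nu)\le gw\ord_\nu(D)$. Equality holds in the last formula only for $\nu=D$. Further $a(D)=gw$ and $b(D)=1$.
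\item If the center of $\nu$ meets $U$, then $a(\nu)\le-1$, with equality only for the divisors of $U$.
\end{itemize}

Take $\nu=D'$. Since $a(D')>0$, its center lies in $D$, and
\[
gw'=a(D')\le gw\ord_{D'}(D)\le gw\,b(D')=gw .
\]
By symmetry $w=w'$. So equality holds throughout and $D'=D$.

Next let $\nu$ be a divisor of $U'$ and suppose that its center lies in $D$. Then $b(\nu)>0$, so the solutions for $H'$ are not tangent to $\nu$. The solution through a general point of $\nu$ then corresponds to a solution for $H$ which reaches $D$ at a time in $T$. But solutions stay in the spaces $U$. So the center meets $U$, and $a(\nu)=-1$ shows that $\nu$ is a divisor of $U$. By symmetry, $\phi:X\dashrightarrow X'$ is an isomorphism in codimension one for general $t$.

Extend $\phi$ to $X\times\C^*$ by the identity on $\C^*$. The valuation of the special fiber is given by $\ord_{\bZ}(\sum u_k\hbar^k)=\min(\ord_Du_k+k)$ for $u_k\in\C(X)$. So it is preserved as well, and $\cX\dashrightarrow\cX'$ is an equivariant isomorphism in codimension one which preserves $N$. By Section~\ref{s31} it is a composition of flops. By Proposition~\ref{P2}, $f$ is an isomorphism in codimension one. It preserves $\sigma$ and $\partial$, and therefore the homogeneous Hamiltonian. This proves~1.

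In the situation of 2.\ we have $f\in\Bir(H_0)$. By Proposition~\ref{P2}, $\phi_*$ is the composition of $f_*$ with a product of reflections $s_E$. Formula \eqref{e3} gives $\theta'=\phi_*\theta$. Suppose that $\phi_*$ is the identity. For an ample $A$ and large $k$, the transform of $A+kN$ is then ample, so $\cX\dashrightarrow\cX'$ is an isomorphism. It maps the open cell to the open cell. Hence $x_i'$ is a homogeneous polynomial of degree $w_i$ in $\hbar,x$, and the same holds for the inverse map.
\end{proof}

\section{The case of an integrable leading part}

We call $H_0$ \emph{integrable} if there are homogeneous polynomials $h_1,\dots,h_g$, Poisson commuting with each other and with $H_0$, such that their general common level set is connected and the solutions on their common zero set are rational. We assume this in Sections~\ref{s51} and~\ref{s52}.

The first integrals extend to a map $h:Z\to\C^g$. Since $h^{-1}(0)\subset Z_0$, Lemma~\ref{L2} and homogeneity show that $h$ is proper and that all its fibers have dimension $g$. Every component of a fiber is invariant under the flow and so meets $\C^{2g}$. Thus the fibers are connected. On a general fiber the Hamiltonian fields of the $h_i$ commute and are independent at every point. So this fiber is an abelian variety, the \emph{Liouville torus}.

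Let $\Lambda_0\subset\Lambda$ consist of the classes which are numerically trivial on the general fiber, and let $r$ be the rank of $\Lambda/\Lambda_0$. Fix an ample class $A$ on $\bZ$. We use the same letter for its image in $\Lambda$.

\subsection{Affine Weyl groups}\label{s51}

Let $\Delta\subset\C^g$ be an irreducible hypersurface with equation $\delta=0$. The components $E_0,\dots,E_k$ of $h^{-1}(\Delta)$ correspond to the distinct irreducible factors of the polynomial $\delta(h(x))$. Let $a_i>0$ be their multiplicities. Then $\sum a_iE_i=0$ in $\Lambda$. For varying $\Delta$ these are the only relations among such components, since a rational function without zeros and poles on the general fiber is a function of $h$. So the $E_i$ span a space $V_\Delta\subset\Lambda_\Q$ of dimension $k$. Only finitely many $\Delta$ have $k\geq1$.

\begin{Theorem}\label{TC}
Suppose that $k\ge1$. Then the $E_i$ are roots, and
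\[
a_{ij}=2\,\frac{E_j\cdot C_{E_i}}{E_i\cdot C_{E_i}}
\]
is a generalized Cartan matrix of affine type. The $s_{E_i}$ generate a subgroup of $\Gamma$ isomorphic to its affine Weyl group.
\end{Theorem}

\begin{proof}
Join $i\ne j$ if $E_i\cap E_j$ dominates $\Delta$. This graph is connected, because the fibers of $h$ are connected. If $i$ and $j$ are joined, then $E_j$ cuts out a divisor on the general fiber of $E_i\to\Delta$. Take complete intersections of ample divisors in these fibers and use $\sum a_jE_j=0$. One finds that a dense subset of $E_i$ is covered by compact curves $C$, of bounded degree, with $E_i\cdot C<0$ and $N\cdot C=0$.

For large $n$, the big class $L=A+nE_i$ is negative on these curves. So the program of Section~\ref{s31} for $L$ contracts $E_i$. It contracts no other divisor, since the stable base locus of $L$ lies in the closure of $E_i$. Hence $E_i$ is a root.

By Lemma~\ref{L3}, the $a_{ij}$ with $i\neq j$ are integers $\le0$. If $a_{ij}\ne0$, then $i$ and $j$ are joined. Conversely, let $F$ be a component of $E_i\cap E_j$ which dominates $\Delta$. Choose functions $u_1,\dots,u_{g-1}$ on $\C^g$ which are coordinates on $\Delta$ at a general point. The differentials of the $u_l\circ h$ are independent on $F$. Their Hamiltonian fields are tangent to $F$ and span an isotropic space. So $\sigma|_F$ has rank $2g-2$, and Lemma~\ref{L3}(a) gives $a_{ij}\ne0$.

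Thus $(a_{ij})$ is an indecomposable generalized Cartan matrix with the positive null vector $(a_j)$. It is of affine type by \cite[Chapter~4]{Kac}. In particular, some combination $c$ of the curves $C_{E_i}$ with positive coefficients is orthogonal to $V_\Delta$. Since $A\cdot c>0$, the $C_{E_i}$ are linearly independent as functionals on $\Lambda_\Q$. The reflections satisfy the Coxeter relations of the matrix. On the quotient of $\Lambda_\Q$ by the common kernel of the $C_{E_i}$, they give the standard faithful action of the affine Weyl group on weights modulo the null root \cite[Chapter~6]{Kac}.
\end{proof}

By the same reference, the translations in this Weyl group act as
\begin{equation}\label{e5}
L\mapsto L+(L\cdot c)\,\beta,
\end{equation}
where $\beta$ runs through a lattice of full rank in $V_\Delta$.

\subsection{The lattice of translations}\label{s52}

\begin{Theorem}\label{TD}
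The group $\Gamma$ contains a free abelian group of rank $m-r$ which acts trivially on $\Lambda_0$ and on $\Lambda/\Lambda_0$, and which is mapped isomorphically onto a subgroup of finite index of $\Lambda_0$ by $\gamma\mapsto\gamma A-A$.

In particular, let $r=1$ and let the parameters of $H\in{\bf S}(H_0)$ satisfy $\theta\equiv\kappa A$ modulo $\Lambda_0\otimes\C$. Then $H$ has B\"acklund transforms with parameters $\theta+\kappa\ell$ for all $\ell$ in a lattice of rank $m-1$.
\end{Theorem}

\begin{proof}
1.~\emph{Each $h_i$ has degree $>w$.} Otherwise its Hamiltonian field does not raise the degree of polynomials, and its flow preserves $\C^{2g}$. On a general torus this flow is a nontrivial one-parameter group of translations. It cannot preserve the ample divisor $\Theta$.

2.~The generic fiber of $h$ is a torsor under an abelian variety $\mathcal{A}$ over $\C(h)$. Let $\ell\in\Lambda_0$. The map $\mathcal{A}\to\Pic^0$ defined by $A$ is an isogeny. So, after replacing $\ell$ by a multiple, there is a translation $f$ by a rational point of $\mathcal{A}$ such that $f_*A-A=\ell$ on the generic fiber.

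\emph{The map $f$ lies in $\Bir(H_0)$.} It is an isomorphism in codimension one, because $Z$ is smooth, is proper over $\C^g$ and has trivial canonical class. Its conjugates under $\C^*$ satisfy the same equation. This equation has finitely many solutions, so $f$ commutes with $\C^*$. The function $H_0$ is constant on the fibers and is preserved. Finally, $f$ commutes with the Hamiltonian fields of the $h_i$. So the closed form $f^*\sigma-\sigma$ is killed by them and comes from a rational $2$-form on $\C^g$. This form has no poles, since its pullback has none. It has weight $w$, so it vanishes by 1.

3.~Put $V=\bigoplus V_\Delta$, and let $V^\perp\subset\Lambda_0\otimes\Q$ consist of the classes orthogonal to all curves $C_{E_i}$ of Theorem~\ref{TC}. The kernel of an affine Cartan matrix is spanned by its null vector, so $V\cap V^\perp=0$.

Replace $f$ by a power which preserves each of the finitely many $E_i$. By Lemma~\ref{L3}(b) it preserves the classes of the $C_{E_i}$. So $f_*A-A\in V^\perp$, and this class is congruent to a nonzero multiple of $\ell$ modulo $V$. Hence $\Lambda_0\otimes\Q=V\oplus V^\perp$, and the classes $f_*A-A$ span $V^\perp$.

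A translation acts trivially on the N\'eron--Severi group and on $\Pic^0$ of the generic fiber. So $f_*$ is trivial on $\Lambda/\Lambda_0$ and on $(\Lambda_0\otimes\Q)/V$. It fixes $V$ pointwise and preserves $V^\perp$, so it is trivial on $\Lambda_0$. The maps \eqref{e5} are also trivial on $\Lambda_0$ and on $\Lambda/\Lambda_0$, and for them the classes $\gamma A-A$ span $V$.

All these elements lie in the free abelian group ${\rm Hom}(\Lambda/\Lambda_0,\Lambda_0)\subset{\rm GL}(\Lambda)$, on which $\gamma\mapsto\gamma A-A$ is a homomorphism. Choosing $m-r$ of them with independent images proves the first statement. The second one follows from Theorem~\ref{TA}.
\end{proof}

\subsection{Remarks}

1.~\emph{The equation} PII. Let $H=\frac12(p^2-q^4)-\frac t2q^2-\alpha q$, with weights $1$ and $2$ for $q$ and $p$. The principal balances are $q=\pm\tau^{-1}$, and the Laurent solutions give $\theta_\pm=\frac12\pm\alpha$. The factors of $2H_0=(p+q^2)(p-q^2)$ are the roots $E_\pm=\pm2(\Theta_--\Theta_+)$, which form the diagram $A_1^{(1)}$. The reflection in $E_+$ sends $(\theta_+,\theta_-)$ to $(-\theta_+,\theta_-+2\theta_+)$. This is the classical map $\alpha\mapsto-1-\alpha$. For PIV one has $H_0=pq(p-q)$, and the three factors give $A_2^{(1)}$. For PI one has $m=r=1$ and the lattice is zero.

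2.~\emph{Scope.} Theorems~\ref{TA} and~\ref{TB} assume only the Painlev\'e property and the form of $H$. Integrability of $H_0$ is used only to exhibit the affine Weyl groups and the lattice inside $\Gamma$. Theorem~\ref{TA} controls the leading part and the parameters of $H'$, and does not assert that its other coefficients are those of $H$. Transformations which change $t$ are not considered. The equations PIII, PV and PVI require weights $\le0$ (see \cite{C2}) and lie outside the class treated here.

\end{document}
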